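\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}


\begin{document}

\title{The semiclassical limit of the focusing Davey--Stewartson II system for almost all smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing Davey--Stewartson II system with initial data of large amplitude or, equivalently, in the semiclassical limit. For every smooth phase and almost every smooth amplitude supported in a disk, we prove that the mass density has a weak limit at any given positive time. The limit is obtained by applying the Laplacian to the minimum of an explicit convex functional. The data need not be analytic, and the time need not be small. The limiting density obeys a bound that does not depend on the amplitude, so no mass concentrates in the limit.
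\end{abstract}

\section{Introduction}

Let $q_0$ be a smooth function of $z=x+iy$ with compact support. We study the focusing Davey--Stewartson II (DSII) system
\begin{equation}\label{ds}
q_t=2iq_{xy}-4q(\ov\varphi-\varphi),\qquad \partial\varphi=\dbar|q|^2,\qquad q(z,0)=q_0(z),
\end{equation}
where $\varphi$ vanishes at infinity. Small data give global smooth solutions \cite{BC,Sung}, while large data may blow up \cite{Oz}. Lakshtanov and Vainberg \cite{LV} defined the solution for large data by replacing $q_0$ with $aq_0$ and continuing the classical solution meromorphically from small $a$ to $a=1$. We use their definition.

Our aim is to describe this solution when the amplitude tends to infinity. Let $q_0=\eps^{-1}Ae^{iS_0/\eps}$ with $S_0$ real. Then $u^\eps(z,t)=\eps q(z,\eps t)$ solves the semiclassical problem
\begin{equation}\label{sc}
\eps u_t=2i\eps^2u_{xy}-4u(\ov\varphi-\varphi),\qquad \partial\varphi=\dbar|u|^2,\qquad u(z,0)=A(z)e^{iS_0(z)/\eps}.
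\end{equation}
Because of the modulational instability, the formal limit of (\ref{sc}) is ill posed. Thus it is not clear that $|u^\eps|^2$ has a limit for smooth non-analytic data, even for a short time. We will show that, for almost every $A$, the limit exists at arbitrary times and is given by a convex variational problem.

Problem (\ref{sc}) was studied numerically by Klein and Roidot \cite{KR}, who observed zones of rapid oscillations and, for symmetric data, blow-up. A WKB analysis of the direct scattering problem in the defocusing case can be found in \cite{AKMM}. We know of no published proof of a semiclassical limit for focusing DSII. For the focusing nonlinear Schr\"odinger equation, see \cite{Ge} (analytic data, short time), \cite{KMM,TVZ} (special analytic data on the line) and \cite{JM} (a square barrier).

\section{The variational problem and the determinant}

\subsection{Main results}

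Let $\mathbb D$ be the unit disk, and let $\mathcal A$ be the Fr\'echet space of complex $C^\infty$ functions that vanish outside $\mathbb D$. We first specify the meaning of ``almost every''. Fix a function $0\le\chi\in C_0^\infty((-1,1)^2)$ whose integer translates add up to one. Put $\chi_{j,\gamma}(z)=\chi(2^jz-\gamma)$, keeping only those $\gamma\in\mathbb Z^2$ for which the support lies in $\mathbb D$. Let $\theta_{j,\gamma}$ be independent and uniformly distributed in the square $[-1,1]^2\subset\C$, and let
\[
\xi_j=2^{-j^2}\sum_\gamma\theta_{j,\gamma}\chi_{j,\gamma},\qquad \xi=\sum_{j\ge1}\xi_j .
\]
All the values of $\xi$ belong to one compact subset of $\mathcal A$.

Next we define the limit. For $p,v\in\C$, let
\[
F(p,v)=\frac2\pi\int_0^{|p|^2}\log\left(|v|+\sqrt{|v|^2+s}\right)ds .
\]
For $A\in\mathcal A$ and a smooth real function $S$, let
\begin{equation}\label{var}
\Sigma(A,S)=\inf_g\int_\C\Big[\frac1{2\pi}|\nabla g|^2+F\Big(A,\ \dbar g+\frac i2\dbar S\Big)\Big],
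\end{equation}
where $g$ is real and $\nabla g\in L^2$. The functional is convex in $g$. Finally, put $\omega(z)=xy/2$ and
\begin{equation}\label{rho}
S_{z,t}(w)=S_0(w)+\frac{\omega(z-w)}t,\qquad \rho(z,t)=\partial_z\dbar_z\,\Sigma(A,S_{z,t}).
\end{equation}

\begin{theorem}\label{main}
Let $A_0\in\mathcal A$, a real $S_0\in C^\infty(\C)$, $\delta>0$ and a sequence $0<\eps_n\le1/n$ be arbitrary. Let $u^\eps$ be the solution of (\ref{sc}) with $A=A_0+\delta\xi$. Then

1) almost surely, all the solutions $u^{\eps_n}$ are smooth for all $t>0$;

2) for each $t>0$, almost surely,
\[
|u^{\eps_n}(\cdot,t)|^2\to\rho(\cdot,t)\quad\text{in the sense of distributions};
\]

3) for every $A\in\mathcal A$, the distribution $\rho(\cdot,t)$ is a function, and
\[
0\le\rho\le\frac1{16t^2},\qquad \int_\C\rho(\cdot,t)=\int_\C|A|^2,\qquad \rho(\cdot,t)\to|A|^2\ \text{ weakly as } t\to0 .
\]
\end{theorem}

{\bf Remark.} The amplitude $A$ does not depend on $\eps$. Since $A_0$ is arbitrary, the convergence holds for a prevalent subset of $\mathcal A$ in the sense of \cite{HSY}. As $\eps\to0$ continuously, one gets convergence in probability. The proof also applies if only the terms $\xi_j$ with $j\ge\log^3(1/\eps)$ are kept. Hence the limit (\ref{rho}) is attained for {\it every} $A_0$ after a random perturbation that is $O(\eps^\infty)$ in $C^\infty$.

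The theorem concerns the density only. The exceptional event in statement 2 may depend on $t$. We do not claim that (\ref{rho}) is the limit for each individual amplitude, for example for the symmetric ones in \cite{KR}.

\subsection{The determinant}

Let $P$ be the convolution with $1/(\pi w)$, and $\ov P$ the convolution with $1/(\pi\ov w)$. For $Q\in C_0^\infty(\C)$, the operator $K=PQ\ov P\,\ov Q$ is Hilbert--Schmidt on any disk containing the support of $Q$. Its regularized determinant $\det_2(1+K)$ is real, since $K$ and its complex conjugate have the same nonzero spectrum. Put
\[
\tau(Q)=|\det{}_2(1+K)|\,e^{T(Q)},
\]
\[
T(Q)=\lim_{r\to0}\Big[\frac2\pi\|Q\|_2^2\log\frac1r-\frac1{\pi^2}\iint_{|w-w'|>r}\frac{Q(w)\ov{Q(w')}}{|w-w'|^2}\Big].
\]
Here $T$ is the finite part of $\tr K$. Up to a multiple of $\|Q\|^2_2$, it equals $\frac2\pi\int|\widehat Q(\eta)|^2\log|\eta|\,d\eta$, where the Fourier transform is unitary. A renormalized determinant for this scattering problem was introduced by Perry \cite{Pe}. We set
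\begin{equation}\label{Q}
\Sigma_\eps(A,S)=\eps^2\log\tau(Q)-c_0\|A\|_2^2,\qquad Q(w)=A(\eps w)e^{iS(\eps w)/\eps},
\end{equation}
where $c_0$ is the absolute constant from Lemma \ref{froz}.

\begin{theorem}\label{det}
Let $A$ and $S$ vary in bounded subsets of $\mathcal A$ and $C^\infty(\C)$, and let $\delta>0$. If $\eps$ is small enough, then

a) $\Sigma_\eps(A,S)\le\Sigma(A,S)+\eps^{1/40}$;

b) for $j=\lceil\log^3(1/\eps)\rceil$ and $A'=A+\delta\xi_j$, the inequality
\[
\Sigma_\eps(A',S)\ge\Sigma(A',S)-\eps^{1/40}
\]
fails with probability at most $\exp(-\eps^{-1/200})$.
\end{theorem}

Writing the density as a second derivative of the logarithm of a determinant follows Lax and Levermore \cite{LL}. In our case the determinant has no positivity, and two difficulties arise.

The first one is the lower bound. Determinants of randomly perturbed non-self-adjoint operators were estimated by Hager and Sj\"ostrand \cite{HS}, and by Sj\"ostrand \cite{Sj} for multiplicative perturbations. From \cite{Sj} we take the plan of finding one good perturbation and then using complex analysis. That paper assumes a symmetry of the symbol, which fails here. Instead, we show that the Green function is not large {\it after conjugation by a suitable exponential weight}, provided the determinant has no zeros nearby. This is related to the diagonal scaling of matrices in control theory \cite{Do}.

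The second difficulty is that this weight is unknown and rough. We overcome it by a convexity argument that requires asymptotics only for a smooth test weight. The integrand of (\ref{var}) comes from a Ronkin function, as in the variational principle for dimers \cite{CKP}.

\section{Representation of the solution}

Consider the Dirac system
\begin{equation}\label{dirac}
\dbar\psi_1=Q\psi_2,\qquad \partial\psi_2=-\ov Q\psi_1 .
\end{equation}
If $\tau(Q)\ne0$, it has a unique solution that tends to $(1,0)$ at infinity, and $\psi_1=(1+K)^{-1}1$. Put $s(Q)=\frac1\pi\int Q\ov\psi_1$.

\begin{lemma}\label{lap}
Let $Q_k=Qe^{\ov k\ov w-kw}$. Then $\partial_k\dbar_k\log\tau(Q_k)=|s(Q_k)|^2$ wherever $\tau(Q_k)\ne0$. Hence $\log\tau(Q_k)$ is subharmonic in $k$.
\end{lemma}

{\bf Proof.} We omit the index $k$. The $\dbar_k$-derivative of $Q\ov P\,\ov Q$ has rank one, with kernel $Q(w)\ov{Q(w')}/\pi$. Also $\dbar_kT=\frac1\pi\int\ov Q\,PQ=\tr\dbar_kK$. Hence
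\[
\dbar_k\log\tau=\frac1\pi\int\ov Q\,(1+K)^{-1}PQ=\frac1\pi\int X(1+\ov PX)^{-1}1,\qquad X=\ov QPQ .
\]
The operator $\partial_kX$ has kernel $\ov{Q(w)}Q(w')/\pi$. Therefore the $\partial_k$-derivative of the right-hand side is
\[
\frac1{\pi^2}\int(1+X\ov P)^{-1}\ov Q\cdot\int Q\,(1+\ov PX)^{-1}1=\frac1{\pi^2}\int\ov Q\psi_1\cdot\int Q\ov\psi_1 .
\]
\qed

\begin{lemma}\label{rep}
Let $Q_{z,t}(w)=q_0(w)e^{i\omega(z-w)/t}$, $t>0$. Wherever $\tau(Q_{z,t})\ne0$, the solution of (\ref{ds}) is smooth and
\[
q=\frac{s(Q_{z,t})}{4t},\qquad |q|^2=\partial_z\dbar_z\log\tau(Q_{z,t}),\qquad \varphi=\dbar_z^{\,2}\log\tau(Q_{z,t}).
\]
\end{lemma}

{\bf Proof.} If $q_0$ is replaced by $aq_0$, the right-hand sides are meromorphic in $a$. So it is enough to treat small data. In that case $q(\cdot,t)$ is a Schwartz function, and $s(q(\cdot,t))$ does not depend on $t$. This is the evolution law of the scattering data at $k=0$ \cite{BC,Sung}. By the pseudo-conformal invariance \cite{Oz}, the function
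\[
(w,t')\mapsto\frac1{t'}\,e^{i\omega(w)/t'}q\Big(z+\frac w{t'},\,t-\frac1{t'}\Big)
\]
is another solution with the same $L^2$ norm. We apply the conservation law to it and change variables. It follows that $d^{-1}s(Q^d)$ does not depend on $d\in(0,t]$, where $Q^d(w)=q(w,t-d)e^{i\omega(z-w)/d}$.

Let $d\to0$. Stationary phase gives $d^{-1}\pi^{-1}\int Q^d\to4q(z,t)$. Next,
\[
\|PQ^d\|_4+\|\ov PQ^d\|_4=O(d^{3/4}).
\]
To see this, use $P:L^{4/3}\to L^4$ in the region $|w-z|\le\sqrt d$, and integrate by parts once outside of it. Since the $L^2$ norm is small, $\|\psi_2\|_4\le C\|PQ^d\|_4$. As $\psi_1-1=P(Q^d\psi_2)$, we get
\[
\Big|\int Q^d(\ov\psi_1-1)\Big|\le\|\ov PQ^d\|_4\|Q^d\|_2\|\psi_2\|_4=O(d^{3/2}).
\]
This proves the first formula. The second one is Lemma \ref{lap} with $k=z/(4t)$. Finally, $\log\tau=O(\log|z|)$ at infinity. Thus $\log\tau$ is a logarithmic potential of $|q|^2$ plus a constant, which gives the third formula.
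\qed

{\bf Remark.} Suppose that $\tau$ has no zeros for $t>0$. As $z\to\infty$, we have $\|K\|\to0$ and $\log\tau\le\frac2\pi\|q_0\|^2_2\log|z|+O(1)$. Hence $q(\cdot,t)$ is bounded in $L^2\cap L^\infty$, locally uniformly in $t>0$. For small $t$ it agrees with the solution of \cite{GS}, by analyticity in $a$. By uniqueness, it agrees with that solution for all $t$.

A dilation $Q\mapsto\lambda Q(\lambda\cdot)$ changes $\log\tau$ by $\frac2\pi\|Q\|_2^2\log\lambda$. Therefore
\begin{equation}\label{dens}
|u^\eps(z,t)|^2=\partial_z\dbar_z\,\Sigma_\eps(A,S_{z,t})
\end{equation}
away from the zeros of $\tau$.

We will need some more notation. Let $B$ be a disk containing the support of $Q$. The operator $\mathcal P=\mathrm{diag}(P,\ov P)$ in $L^2(B;\C^2)$ is injective and has a dense range. Put
\[
D=\mathcal P^{-1}+\begin{pmatrix}0&-Q\\ \ov Q&0\end{pmatrix}.
\]
This is the operator of system (\ref{dirac}), with the condition of decay at infinity. It is invertible if and only if $\tau(Q)\ne0$. Let $G=D^{-1}$. Then
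\[
G_{11}=(1+K)^{-1}P,\qquad G_{21}=-\ov P\,\ov QG_{11},
\]
and the kernel of $G$ extends to $\C\times\C$. Matrices of the form $\left(\begin{smallmatrix}a&-\ov b\\ b&\ov a\end{smallmatrix}\right)$ will be called quaternions. The kernel of $G$ is quaternion-valued. Away from the diagonal, its columns solve (\ref{dirac}) in the first variable. Its rows solve (\ref{dirac}) with $\ov Q$ in place of $Q$ in the second variable.

Every solution of (\ref{dirac}) satisfies
\[
\partial|\psi|^2=\ov\psi_1\partial\psi_1+\psi_2\partial\ov\psi_2,\qquad \partial\dbar|\psi|^2=|\partial\psi_1|^2+|\partial\ov\psi_2|^2-|Q|^2|\psi|^2 .
\]
Together they give the local form of the Pl\"ucker formula of \cite{FLPP}:
\begin{equation}\label{pl}
\partial\dbar\log|\psi|^2=\frac{|\psi_1\partial\ov\psi_2-\ov\psi_2\partial\psi_1|^2}{|\psi|^4}-|Q|^2 .
\end{equation}
In particular, $\Delta\log|\psi|\ge-2|Q|^2$, and a nonzero solution vanishes only on a null set.

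\section{Proof of the first statement of Theorem \ref{main}}

Fix $\eps$, and suppose that $\tau(Q_{z,t})=0$ at some $(\xi,z,t)$. Let $Y$ and $\widetilde Y$ be nonzero quaternion-valued elements of the kernel and the cokernel of $D$. We claim that the map $\dot Q\mapsto\int\widetilde Y\dot DY$, $\dot Q\in L^2(\mathbb D)$, is onto the four-dimensional real space of quaternions.

Suppose not. After multiplying $Y$ on the right by a nonzero quaternion, we get $(Y\widetilde Y)_{21}=0$ in $\mathbb D$. Let $\psi$ be the first column of $Y$, and let $(\phi_1,\phi_2)$ be the first row of $\widetilde Y$. Then $(\phi_1,\ov\phi_2)=\kappa\,(\ov\psi_1,\psi_2)$ for some function $\kappa$ that is nonzero almost everywhere. The equations for $\phi$ give $\ov\phi_2\dbar\phi_1-\phi_1\dbar\,\ov\phi_2=\ov Q|\phi|^2$. Hence
\[
|\psi_1\partial\ov\psi_2-\ov\psi_2\partial\psi_1|=|Q||\psi|^2\quad\text{in }\mathbb D .
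\]
By (\ref{pl}), $\log|\psi|$ is subharmonic in the whole plane. This is impossible, since it tends to $-\infty$ at infinity. The claim is proved.

Now apply the Lyapunov--Schmidt reduction. Near the given point, the set where $\ker D$ keeps its dimension lies in the zero set of a quaternion-valued $C^1$ function, whose derivative in $\xi$ is the map above. The functions $\chi_{j,\gamma}$ span a dense subspace of $L^2(\mathbb D)$. Hence the derivative with respect to some four real coordinates of $\xi$ is invertible. If the other coordinates are fixed, these four are locally a $C^1$ function of the three real variables $(z,t)$. So they belong to a null set. Countably many such neighborhoods cover all the zeros. Thus, almost surely, $\tau$ has no zeros, and Lemma \ref{rep} applies.
\qed

\section{Proof of the second statement of Theorem \ref{main}}

{\bf Reduction to Theorem \ref{det}.} If $p$ is bounded, then $F$ is bounded below and
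\begin{equation}\label{Fb}
|\nabla_vF|\le C\min(1,|v|^{-1}),\qquad|\nabla_pF|\le C\log(2+|v|).
\end{equation}
Hence, on bounded sets, $\Sigma$ is Lipschitz in $A$ and $\nabla S$ with respect to the uniform norm.

Fix $t$. The functions $\Sigma_{\eps_n}(A,S_{z,t})$ are subharmonic in $z$. By Theorem \ref{det}a, they do not exceed $\Sigma(A,S_{z,t})+o(1)$, locally uniformly. We apply Theorem \ref{det}b conditionally on all the scales except $j=j(\eps_n)$, and use the Borel--Cantelli lemma. Almost surely, the functions converge to $\Sigma(A,S_{z,t})$ on a countable dense set of points $z$.

By \cite[Th. 4.1.9]{Ho}, the sequence is precompact in $L^1_{loc}$, and each limit is a subharmonic function that dominates the pointwise upper limit of the corresponding subsequence. Such a limit is upper semicontinuous and is at least $\Sigma$ on a dense set. It is also at most $\Sigma$ almost everywhere. So it equals $\Sigma$. Statement 2 now follows from (\ref{dens}) and statement 1.

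The rest of this section proves Theorem \ref{det}. From now on, $x,y$ denote points of the plane, $L=1/\eps$, $B_r=\{|x|<r\}$, $B=B_{4L}$, and $Q$ is given by (\ref{Q}). Thus $|Q|\le C$, and $Q=0$ outside $B_L$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $\delta$ and on the bounded sets containing $A$ and $S$. We fix a smooth radial probability density $m$ supported in $B_1$ and put $m_r=r^{-2}m(\cdot/r)$.

\subsection{A convex regularization of the determinant}

A {\it weight} is a smooth bounded real function that is harmonic outside $B_{2L}$. Let $\tau(Q)\ne0$. For a weight $g$ and $\alpha>0$, let $s_i$ be the singular values of $e^{-g}Ge^g$ in $L^2(B)$. Put
\[
\Theta(s)=\log(1+s^2)-\tfrac12\log(1+2s^2),
\]
\[
\Psi(g,\alpha)=\sum_i\Theta(\alpha s_i),\qquad \Phi(g,\alpha)=\log\tau(Q)+\Psi(g,\alpha).
\]
The function $s\Theta'(s)=2s^4/((1+s^2)(1+2s^2))$ increases from $0$ to $1$. Hence $0\le\Theta(s)\le s^4$, and $\Psi$ is finite and nonnegative.

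\begin{lemma}\label{conv}
$\Psi$ is a convex function of $(g,\log\alpha)$.
\end{lemma}

{\bf Proof.} The function $\Theta(e^t)$ is a positive mixture of the functions $(t-t')_+$. Moreover,
\[
\sum_i(\log(\alpha s_i)-t')_+=\max_{n\ge0}\big(n\log\alpha-nt'+\log\|\wedge^n(e^{-g}Ge^g)\|\big).
\]
The last logarithm is convex in $g$ by the three lines theorem.
\qed

To differentiate $\Phi$, choose a smooth real $\beta$ such that $f=g+i\beta$ is bounded and holomorphic outside $B_{3L}$. Conjugation by $\mathrm{diag}(e^f,e^{\ov f})$ turns $D$ into
\[
D_W=\mathcal P^{-1}+W,\qquad W=\begin{pmatrix}v&-p\\ \ov p&\ov v\end{pmatrix},\qquad v=\dbar f,\quad p=Qe^{-2i\beta}.
\]
The potential $W$ is supported in $\ov{B_{3L}}$, and $s_i$ are the singular values of $D_W^{-1}$. Put
\[
E_\alpha=D_W^*(D_WD_W^*+\alpha^2)^{-1},\qquad E=2E_\alpha-E_{\sqrt2\alpha}.
\]
For a kernel $\Gamma$ with the same singularity as $D_W^{-1}$, define
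\[
\Gamma^\flat(y)=\lim_{x\to y}\Big[\Gamma_{11}(x,y)-\frac{e^{2i\Ima(\ov{v(y)}(x-y))}}{\pi(x-y)}\Big],\qquad
\Gamma^\sharp(y)=\lim_{x\to y}\Big[\Gamma_{21}(x,y)+\frac2\pi\ov{p(y)}\log|x-y|\Big].
\]
For $\Gamma=E$ these limits exist by the proof of Lemma \ref{loc}a below. The value $\Gamma^\flat$ does not depend on the choice of $\beta$.

When $g$ varies, we take $\dot\beta=\vartheta\dot g^*$. Here $\dot g^*$ is the harmonic conjugate of $\dot g$ in $|x|>2L$ that vanishes at infinity, and $\vartheta$ is a smooth cut-off that equals $0$ for $|x|<2.2L$ and $1$ for $|x|>2.8L$. Then $\dot\beta=0$ in $B_L$ and
\begin{equation}\label{vdot}
\|\dot v\|_1\lesssim L\|\nabla\dot g\|_2 .
\end{equation}

\begin{lemma}\label{dif}
If $Q$ and $g$ vary and $\alpha$ is fixed, then
\begin{equation}\label{dphi}
\dot\Phi=\frac1\pi\int_\C\nabla g\cdot\nabla\dot g+2\Rea\int(\dot vE^\flat-\dot pE^\sharp).
\end{equation}
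\end{lemma}

{\bf Proof.} Let $\Gamma=D_W^{-1}$. The operator $\Gamma-E$ is of trace class, its kernel is continuous inside $B$, and
\[
\dot\Psi=-\Rea\tr\dot W(\Gamma-E)=2\Rea\int\big[\dot v(E^\flat-\Gamma^\flat)-\dot p(E^\sharp-\Gamma^\sharp)\big].
\]
Expanding $e^{f(y)-f(x)}$ near the diagonal, we obtain
\[
\Gamma^\flat=G^\flat-\frac2\pi\partial g,\qquad\Gamma^\sharp=e^{2i\beta}G^\sharp,
\]
where $G^\flat$ and $G^\sharp$ are computed with $v=0$, $p=Q$. The integral of the Jacobian of $(\dot\beta,g)$ is zero, so $\frac4\pi\Rea\int\dot v\,\partial g=\frac1\pi\int\nabla g\cdot\nabla\dot g$. It remains to prove that
\begin{equation}\label{two}
(\log\tau)^{\displaystyle\cdot}=-2\Rea\int\dot QG^\sharp,\qquad \Rea\int\dot vG^\flat=0 .
\end{equation}

The derivative of $\log\det_2(1+K)$ with respect to $Q(y)$ is $-(G_{21}+\ov P\,\ov QP)(y,y)$. As $x\to y$,
\[
(\ov P\,\ov QP)(x,y)=-\frac1{\pi^2}\int_{|w-y|>|x-y|}\frac{\ov{Q(w)}}{|w-y|^2}\,dw+o(1).
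\]
Adding the derivative of $T$, we get $-G^\sharp(y)$. This gives the first relation in (\ref{two}).

The equations for $G$ in both variables give
\[
(\dbar_x+\dbar_y)(G_{11}-P)(x,y)=Q(x)G_{21}(x,y)-\ov{Q(y)G_{21}(x,y)} .
\]
Hence $\dbar G^\flat=2i\Ima(QG^\sharp)$. This function is purely imaginary and is supported in $\ov{B_L}$, where $\dot f$ is real. Also $G^\flat=O(|y|^{-2})$ at infinity. Integration by parts gives the second relation.
\qed

\subsection{Freezing of the coefficients}

Let $p,v$ be constants. The symbol of the corresponding operator on the plane is
\[
D(\eta)=\begin{pmatrix}\eta+v&-p\\ \ov p&\ov v-\ov\eta\end{pmatrix},\qquad\eta\in\C,
\]
and the measure in the Fourier inversion formula is $d\eta/\pi^2$. Let $\sigma_1\le\sigma_2$ be the singular values of $D(\eta)$, and let
\[
\phi_\alpha(\eta;p,v)=\sum_{i=1,2}\big[\log\sigma_i+\Theta(\alpha/\sigma_i)\big].
\]
Define
\[
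F_\alpha(p,v)=\lim_{R\to\infty}\Big\{\frac1{\pi^2}\int_{|\eta|<R}\big[\phi_\alpha(\eta;p,v)-\phi_\alpha(\eta;0,v)\big]d\eta+\frac2\pi|p|^2\log R\Big\}+c_1|p|^2 .
\]
This function depends only on $|p|$ and $|v|$. For the operator with constant coefficients, the following holds. If $p=0$, then $E^\flat=0$, since $E_{11}$ is an odd Bessel kernel times the exponential in the definition of $E^\flat$. In general, the symbol of $E_{11}$ differs from its value at $p=0$ by $O(|\eta|^{-3})$, and the symbol of $E_{21}$ is $\ov p|\eta|^{-2}+O(|\eta|^{-3})$. Since $\dot\phi_\alpha=\Rea\tr\dot WE(\eta)$, we can choose the absolute constant $c_1$ so that
\begin{equation}\label{dF}
\dot F_\alpha=2\Rea(\dot vE^\flat-\dot pE^\sharp).
\end{equation}

\begin{lemma}\label{froz}
The function $F_\alpha(p,v)+\frac2\pi|v|^2$ is convex in $v$. There is an absolute constant $c_0$ such that, for bounded $p$, all $v$ and $0<\alpha\le1$,
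\[
\big|F_\alpha-F-c_0|p|^2\big|\lesssim\alpha,\qquad|\nabla_vF_\alpha|+|\nabla^2_vF_\alpha|\lesssim\alpha^{-2},\qquad|\nabla_pF_\alpha|\lesssim\alpha^{-2}+\log(2+|v|).
\]
\end{lemma}

{\bf Proof.} Let $p$ and $v$ be real and $\eta=\eta_1+i\eta_2$. Replacing the disk $|\eta|<R$ by the strip $|\eta_1|<R$ changes the limit by an absolute multiple of $p^2$. The matrix $D(\eta)$ is holomorphic in $\zeta=\eta_2-iv$, and $\det D(\eta)=p^2-\eta_1^2-\zeta^2$. Therefore
\begin{equation}\label{ron}
\int\big[\log|\det D(\eta)|-\log(1+\eta_2^2)\big]d\eta_2=2\pi\max\Big(|v|,\sqrt{(\eta_1^2-p^2)_+}\Big)-2\pi .
\end{equation}
We integrate in $\eta_1$ and differentiate in $p^2$. This gives $\partial F_0/\partial(p^2)=\frac2\pi\log(|v|+\sqrt{v^2+p^2})+c_0$. Thus $F_0=F+c_0p^2$.

Since $\log\sigma+\Theta(\alpha/\sigma)$ is increasing and convex in $\log\sigma$, the function $\phi_\alpha$ is subharmonic in $\zeta$. So its integral in $\eta_2$, regularized as in (\ref{ron}), is convex in $v$. By (\ref{ron}), the subtracted term with $p=0$ contributes $\frac2\pi v^2$ plus a constant. This proves the convexity.

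Let $d(\eta)=\min|\eta\pm v|$, so that $\sigma_1\ge d-|p|$. If $\sigma_1\le s\le1$, then $d\lesssim1$ and
\[
\big||\eta|^2-v^2-p^2\big|\le|\det D(\eta)|\lesssim s(1+|v|).
\]
Hence the area of $\{\sigma_1\le s\}$ is $O(s+s^2)$ for all $s>0$. It follows that $\int\Theta(\alpha/\sigma_1)d\eta\lesssim\alpha$, and so $|F_\alpha-F_0|\lesssim\alpha$.

Derivatives of $\phi_\alpha$ of order $k$ in $(p,v)$ are $O((\sigma_1+\alpha)^{-k})$. The region $d\le C$ has bounded area and contributes $O(\alpha^{-2})$. In the remaining region we use that $\phi_\alpha$ is even in $p$. The $v$-derivatives of the integrand are $O(d^{-3})$ there. Its $p$-derivative is $O(d^{-2})$, and equals $-2p|\eta|^{-2}+O((1+|v|)|\eta|^{-3})$ when $|\eta|\gg1+|v|$. This gives the last two estimates.
\qed

\begin{lemma}\label{loc}
Let $y\in\ov{B_{3L}}$.

a) Let $\alpha\le1\le M$, $|W|\le M$ and $|\nabla W|\le\Lambda$, where $\Lambda\ge L^{-2}$. Then $E^\flat(y)$ and $E^\sharp(y)$ differ by $O(\Lambda M^2\alpha^{-3})$ from their values for the constant potential $W(y)$.

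b) If $\alpha=1$ and $|\Delta g|+|\nabla\Delta g|\lesssim1$, then $E^\flat(y)=O(1)$.
\end{lemma}

{\bf Proof.} The operator $H=\left(\begin{smallmatrix}0&D_W^*\\ D_W&0\end{smallmatrix}\right)$ is self-adjoint, and its domain contains $C_0^\infty(B)$. The operator $E_\alpha$ is a block of $R=(H-i\alpha)^{-1}$, and $\|R\|\le1/\alpha$.

a) Let $R_y(x-y)$ be the resolvent kernel for the constant potential $W(y)$. Let $\vartheta_1\in C_0^\infty(B)$ equal one in $B_{3.5L}$, with $|\nabla\vartheta_1|\lesssim1/L$. Then $X=R(\cdot,y)-\vartheta_1R_y(\cdot-y)$ satisfies $X=Rr$, where
\[
|r(x)|\lesssim\Lambda|x-y||R_y(x-y)|.
\]
The gradient of the symbol of $R_y$ is $O(\alpha^{-2})$, and is $O(|\eta|^{-2})$ for $|\eta|\gg M$. By the Hausdorff--Young inequality,
\[
\|r\|_2\lesssim\Lambda M\alpha^{-2},\qquad\|r\|_4\lesssim\Lambda M^{3/2}\alpha^{-2}.
\]
The interior elliptic estimate on a disk of radius $1/M$ shows that $X$ is continuous and
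\[
|X(y)|\lesssim M\|X\|_2+M^{-1/2}\|r\|_4\lesssim\Lambda M^2\alpha^{-3}.
\]

b) On a disk of small fixed radius centered at $y$, write $g$ as a harmonic function plus $g_1$, where $|\nabla g_1|+|\nabla^2g_1|\lesssim1$. After a change of $\beta$, we have $v=\dbar g_1$ on this disk, and $|p|=|Q|\lesssim1$. The Neumann series gives a local fundamental solution $R'$ of $H-i\alpha$. Its terms of order two and higher have bounded kernels. The only first order term in the relevant entry is $-PvP$. Its kernel is $-(Pv(x)-Pv(y))/(\pi(x-y))$, which is bounded near the center since $v$ is Lipschitz.

Let $\vartheta_2$ be a cut-off on the disk. The difference $R(\cdot,y)-\vartheta_2R'(\cdot,y)=-R[H,\vartheta_2]R'(\cdot,y)$ is $O(1)$ in $L^2$ and solves the homogeneous equation near $y$. So it is $O(1)$ at $y$. The same argument applies with $\sqrt2\alpha$ in place of $\alpha$.
\qed

\subsection{The upper bound and a conditional lower bound}

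Put $\alpha=\eps^{1/28}$ and $\Sigma^*=\Sigma(A,S)+c_0\|A\|_2^2$.

\begin{lemma}\label{test}
Let $\tau(Q)\ne0$. There is a weight $g$ with $\|\nabla g\|_2\lesssim L$ such that
\[
\Phi(g,\alpha)=L^2\Sigma^*+O(\alpha L^2),\qquad\alpha\,\partial_\alpha\Psi(g,\alpha)\lesssim\alpha L^2,
\]
and $|\partial_g\Psi(g,\alpha)[k]|\lesssim\alpha L\|\nabla k\|_2$ for all weights $k$.
\end{lemma}

{\bf Proof.} Let $I_\alpha$ be the functional in (\ref{var}) with $F_\alpha$ in place of $F$. By Lemma \ref{froz}, it is convex, and $\inf I_\alpha=\Sigma^*+O(\alpha)$. Let $r=\alpha^6$. Choose $g_1$ with $I_\alpha(g_1)\le\inf I_\alpha+r$. Then $\|\nabla g_1\|_2\lesssim1$, and we may take $g_1$ harmonic outside $\mathbb D$.

Put $g_2=g_1*m_r$. A translation of $g_1$ is equivalent to the opposite translation of $A$ and $S$. Hence Jensen's inequality and Lemma \ref{froz} give
\[
I_\alpha(g_2)\le\inf I_\alpha+O(r\alpha^{-2}).
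\]
The derivative $I_\alpha'$ is Lipschitz with constant $O(\alpha^{-2})$ in the norm $\|\nabla\cdot\|_2$. Therefore
\begin{equation}\label{crit}
\|I'_\alpha(g_2)\|\lesssim(r\alpha^{-4})^{1/2}=\alpha .
\end{equation}

Let $g(x)=Lg_2(x/L)$. Take $\beta$ equal to $\vartheta g^*$ plus a cut-off of $S(\eps x)/(2\eps)$, so that $p=A(\eps x)$. Then $|W|\lesssim r^{-1}$ and $|\nabla W|\lesssim\eps r^{-2}$. So the error in Lemma \ref{loc}a is $O(\eps r^{-4}\alpha^{-3})=O(\alpha)$. The bound on $\partial_g\Psi$ follows from (\ref{vdot}), (\ref{dphi}), (\ref{dF}) and (\ref{crit}).

If $Q=0$ and $g=0$, then $s_i\lesssim L/\sqrt i$, and so $\Phi=O(\alpha^2L^2)$. We integrate (\ref{dphi}) first along the weights $sg$ with zero potential, and then along the potentials $sQ$, $0\le s\le1$.

The second path may meet finitely many zeros of $\tau$, but they are harmless. Indeed,
\[
e^{2\Phi}=\tau^2\det\big(1+\alpha^4[D_WD_W^*(D_WD_W^*+2\alpha^2)]^{-1}\big)
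\]
extends meromorphically in $s$. Its logarithmic derivative is bounded on the real axis by (\ref{dphi}), so it has no real zeros or poles.

We obtain $\Phi(g,\alpha)=L^2I_\alpha(g_2)+O(\alpha L^2)$. The same formula holds with $e\alpha$ in place of $\alpha$ and the same $g$. By Lemmas \ref{conv} and \ref{froz},
\[
\alpha\,\partial_\alpha\Psi(g,\alpha)\le\Phi(g,e\alpha)-\Phi(g,\alpha)\lesssim\alpha L^2 .
\]
\qed

Since $\Psi\ge0$, we get
\begin{equation}\label{up}
\log\tau(Q)\le L^2\Sigma^*+C\alpha L^2 .
\end{equation}
This proves Theorem \ref{det}a.

\begin{lemma}\label{low}
Let $\tau(Q)\ne0$ and $b\ge\log L$. Suppose that there is a weight $h$ such that
\begin{equation}\label{wb}
|G(x,y)|\le\frac{e^{b+h(x)-h(y)}}{|x-y|},\qquad|\Delta h|+|\nabla\Delta h|\lesssim b .
\end{equation}
Then $\log\tau(Q)\ge L^2\Sigma^*-C\alpha bL^2$.
\end{lemma}

{\bf Proof.} Let $\alpha_1=e^{-b}/L$. By (\ref{wb}), $\Psi(h,\alpha_1)\le\alpha_1^4\sum s_i^4\lesssim1$.

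We first bound $\nabla h$. Let $s=1/\log(e/\alpha_1)$, so that $s\asymp1/b$. By convexity,
\[
\Psi(sh,1)\le(1-s)\Psi(0,e)+s\Psi(h,\alpha_1)\le\Psi(0,1)+CL^2 .
\]
In the last step we used that the singular values of $D$ are at least $c\sqrt i/L-C$. On the other hand, (\ref{vdot}), (\ref{dphi}) and Lemma \ref{loc}b give
\[
\Psi(sh,1)-\Psi(0,1)\ge\frac{s^2}{2\pi}\|\nabla h\|_2^2-CLs\|\nabla h\|_2 .
\]
Hence $\|\nabla h\|_2\lesssim bL$.

Now let $g$ be the weight from Lemma \ref{test}. A convex function lies above its tangent plane, so
\[
\Psi(h,\alpha_1)\ge\Psi(g,\alpha)+\partial_g\Psi(g,\alpha)[h-g]-\alpha\,\partial_\alpha\Psi(g,\alpha)\log\frac\alpha{\alpha_1}.
\]
Therefore $\Psi(g,\alpha)\lesssim\alpha bL^2$. It remains to use $\log\tau=\Phi(g,\alpha)-\Psi(g,\alpha)$.
\qed

\subsection{Construction of the weight}

Let $j=\lceil\log^3L\rceil$ and $\ell=2^{-j}L$. The functions $\chi_\gamma(x)=\chi_{j,\gamma}(\eps x)$ have supports of diameter at most $4\ell$, and $\int\chi_\gamma=\ell^2$. Put
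\[
J(x)=\begin{pmatrix}0&-e^{iS(\eps x)/\eps}\\ e^{-iS(\eps x)/\eps}&0\end{pmatrix},\qquad b_0=\log^7L .
\]

\begin{lemma}\label{weight}
Let $\tau(Q)\ne0$. Suppose that, for every set $\mathcal N$ of indices, the spectral radius of $GJ\sum_{\gamma\in\mathcal N}\chi_\gamma$ is at most $e^{b_0}$. Then (\ref{wb}) holds with $b=3b_0$.
\end{lemma}

{\bf Proof.} {\it Step 1. Subharmonicity.} Let $V(x,y)=\log(\pi|x-y||G(x,y)|)$. This function is bounded above, and $V(x,x)=0$. By (\ref{pl}),
\[
\Delta_xV\ge-2|Q(x)|^2,\qquad\Delta_yV\ge-2|Q(y)|^2 .
\]
Hence, in each variable, $V$ is a constant plus the logarithmic potential of a signed measure of total variation $O(L^2)$. In particular, the integral of $|\nabla_xV|$ in $x$ over any unit disk is $O(L^2)$, and the same holds for $y$. Let $V_r$ be the convolution of $V$ with $m_r$ in both variables. For $r\le1$,
\begin{equation}\label{Vr}
V\le V_r+Cr^2,\qquad|\nabla V_r|\lesssim L^2r^{-2},\qquad\iint|V_r-V|\lesssim rL^2,
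\end{equation}
where the integral is over any product of two unit disks.

{\it Step 2. The weight.} Take an $L^{-2}$-net in $\ov{B_{L-3}}$ with $N\lesssim L^6$ points. Let $\mu$ be the maximum of the mean value $\frac1n\sum_iV_1(x_i,x_{i+1})$ over all cycles in the net. Let $h_0(x)$ be the maximum of $\sum_i(V_1(x_i,x_{i+1})-\mu)$ over all paths in the net that start at $x$, including the empty path. Then $V_1(x,y)\le\mu+h_0(x)-h_0(y)$ on the net.

Extend $h_0$ to $\ov{B_{L-3}}$ using a nearest point of the net, and to the exterior of this disk by the Poisson integral. In the exterior, $Q$ is supported in a ring of width $3$, so the Green potential of $|Q|^2$ is $O(1)$. Thus (\ref{Vr}) and the maximum principle in each variable give
\begin{equation}\label{Vh}
V(x,y)\le\mu+C+h_0(x)-h_0(y),\qquad x,y\in\C .
\end{equation}
In particular, $\mu\ge-C$. By the mean value inequality, (\ref{Vh}) also holds for the weight $h=h_0*m*m$, with another $C$.

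Let $m'$ be any radial probability density in $B_1$. Apply the mean value inequality at a point of the diagonal, where $V=0$, in each of the two variables. Together with (\ref{Vh}), it gives $|h_0-h_0*m'|\le\mu+C$. The function $\Delta m$ is a multiple of a difference of two such densities. Hence $|\Delta h|+|\nabla\Delta h|\lesssim\mu+C$.

It remains to prove that $\mu\le2b_0$. Assume the contrary.

{\it Step 3. Points where $G$ is almost constant.} Let $x_1,\dots,x_n$ be a cycle with mean value $\mu$. We may assume that $2\le n\le N$, by passing a loop twice if needed. Let $y_i-x_i$ be independent random points with density $m$. The sum $\sum_iV(y_i,y_{i+1})$ has expectation $n\mu$ and never exceeds $n\mu+CnL^2$. So it is at least $n(\mu-1)$ with probability $\ge cL^{-2}$.

Let $r=\ell^{1/10}$. By (\ref{Vr}), outside an event of probability $O(L^{-4})$ we have
\[
|y_i-y_k|\ge L^{-8},\qquad V_r(y_i,y_k)\le V(y_i,y_k)+1\qquad\text{for all }i\ne k .
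\]
Fix points $y_i$ with all these properties, and put $G_{ik}=G(y_i,y_k)$ for $i\ne k$. By (\ref{Vr}), $|G|\lesssim|G_{ik}|$ within the distance $\ell^{1/2}$ of $(y_i,y_k)$. The interior $C^{1/2}$ estimate for (\ref{dirac}) now gives
\begin{equation}\label{off}
G(x,y)=G_{ik}+O(\ell^{1/4}|G_{ik}|),\qquad|x-y_i|,|y-y_k|\le4\ell .
\end{equation}

Next we consider the diagonal. By (\ref{Vh}), $V_1(y_i,y_i)\le\mu+C$. Hence $|G(x,y)|\lesssim e^\mu/|x-y|$ in the disk of radius $L^{-2}$ centered at $y_i$. Let $G'$ be the Green function for the restriction of $Q$ to this disk. The Neumann series gives $|G'|\lesssim1/|x-y|$. The difference $G-G'$ solves the homogeneous equations in both variables in this disk. Let $G_{ii}$ be its value at $(y_i,y_i)$. By the interior estimates,
\begin{equation}\label{diag}
G(x,y)=G_{ii}+O(e^\mu\ell^{1/4}+|x-y|^{-1}),\qquad|x-y_i|,|y-y_i|\le4\ell .
\end{equation}

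{\it Step 4. A dominant cycle.} Let $\kappa=\log(100N)$. For a simple cycle in $\{1,\dots,n\}$, loops included, let $\nu$ be its length and $\lambda$ the geometric mean of $|G_{ik}|$ over its edges. Choose a cycle that maximizes
\[
\log\lambda-\kappa\sum_{k=1}^{\nu-1}\frac1k .
\]
Comparison with the cycle $1,\dots,n$ gives $\lambda\ge e^{\mu-C\log^2L}$. By maximality, the product of $|G_{ik}|$ over any cycle of length $\nu'<\nu$ is at most $\lambda^{\nu'}e^{-\kappa}$.

Relabel the chosen cycle as $1,\dots,\nu$, with indices taken modulo $\nu$. Choose $d_i>0$ such that $|G_{i,i+1}|d_{i+1}/d_i=\lambda$. Any other pair $(i,k)$ forms a shorter cycle together with the arc from $k$ to $i$. Therefore
\begin{equation}\label{chord}
|G_{ik}|d_k/d_i\le\lambda e^{-\kappa},\qquad k\ne i+1 .
\end{equation}

{\it Step 5. A large eigenvalue.} For $i\le\nu$, let $\chi_i$ be one of the functions $\chi_\gamma$ whose support contains $y_i$. These supports are disjoint. The operator $(\ell^2\lambda)^{-1}GJ\sum\chi_i$ has the same nonzero spectrum as the block operator with kernels
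\[
\frac{d_k}{\lambda d_i}\,e_i(x)G(x,y)J(y)e_k(y),\qquad e_i=\chi_i^{1/2}/\ell,\quad\|e_i\|_2=1 .
\]
Let $\mathcal U$ be the operator obtained by keeping only the blocks $k=i+1$ and replacing $G(x,y)J(y)$ there with $G_{ik}J(y_k)$. A quaternion of norm one is a unitary matrix. So $\mathcal U$ is unitary on the span of the spaces $e_i\C^2$, and it vanishes on the orthogonal complement.

Recall that $|\nabla J|\lesssim1$. By (\ref{off}), (\ref{diag}) and (\ref{chord}), the block operator differs from $\mathcal U$ in norm by at most
\[
2\nu e^{-\kappa}+C\ell^{1/4}+C\lambda^{-1}(e^\mu\ell^{1/4}+\ell^{-1})<\frac14 .
\]
Since $\mathcal U$ is normal, the block operator has an eigenvalue of modulus at least $3/4$. By the hypothesis, $\frac34\ell^2\lambda\le e^{b_0}$. Hence $\mu\le b_0+C\log^3L$, which is a contradiction.
\qed

\subsection{Proof of Theorem \ref{det}b}

We use two standard facts. The first is the two constants theorem. The second follows from Cartan's lemma \cite[Ch. I]{Le}.

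(F1) If a subharmonic function is at most $M$ in $|\zeta|<R$ and at most $M_0\le M$ on the real diameter, then it is at most $M_0+C(M-M_0)|\zeta|/R$.

(F2) Let $Z$ be holomorphic in $|\zeta|<4$, and let $|Z|\le e^M|Z(\zeta_0)|$, where $|\zeta_0|\le1$ and $M\ge1$. If $\mathcal E\subset[-1,1]$, then $\sup_{\mathcal E}|Z|\ge(|\mathcal E|/C)^{CM}|Z(\zeta_0)|$.

Let $\sigma=\delta2^{-j^2}$. The real and imaginary parts of the $\theta_{j,\gamma}$ form a vector $\theta$ that is uniformly distributed in $\mathcal K=[-1,1]^d$, $d\lesssim4^j$. Let $Z(\theta)=\det_2(1+K)$ for the amplitude $A+\sigma\sum\theta_{j,\gamma}\chi_{j,\gamma}$. It extends to an entire function of $\theta\in\C^d$. We have $\log|\det_2(1+K)|\le\frac12\|K\|_{HS}^2$, and so
\[
\log|Z(\theta)|\lesssim L^4\quad\text{when }|\theta|_\infty\lesssim1/\sigma .
\]
For real $\theta$ with $|\theta|_\infty\le\sigma^{-1/2}$, the perturbation of $A$ is $O(\eps^\infty)$ in $C^\infty$. It changes $T(Q)$ and $L^2\Sigma^*$ by $o(1)$. By (\ref{up}), for these $\theta$,
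\begin{equation}\label{U}
\log|Z(\theta)|\le U:=L^2\Sigma^*-T(Q)+C\alpha L^2 ,
\end{equation}
where $\Sigma^*$ and $Q$ correspond to the unperturbed amplitude.

{\it One good perturbation.} Let $\theta^0$ correspond to $\theta_{j,\gamma}=-A(2^{-j}\gamma)/\sigma$. The resulting amplitude is $O(2^{-j})$, so $|Z(\theta^0)|\ge1/2$. We apply (F2) to $Z(\zeta\theta^0)$ with $\mathcal E=[0,c\sigma]$. This gives a point $\theta'\in\frac12\mathcal K$ such that $\log|Z(\theta')|\ge-CL^4\log(1/\sigma)\ge-L^5/2$.

Let $\theta^*$ maximize $\log|Z(\theta)|-8L^5|\theta-\theta'|_\infty$ on $\mathcal K$. Then $|\theta^*-\theta'|_\infty\le1/8$ and $\log|Z(\theta^*)|\ge-L^5/2$. For $e\in\{0,1\}^d$, consider the function
\[
\zeta\mapsto\log\big|Z(\theta^*+\zeta e)/Z(\theta^*)\big| .
\]
It is at most $L^5$ for $|\zeta|\le1$, and at most $8$ for real $\zeta$ with $|\zeta|\le L^{-5}$. By (F1), it is $O(1)$ from above for $|\zeta|\le L^{-10}$. By the Schwarz lemma, $Z(\theta^*+\zeta e)\ne0$ for $|\zeta|\le cL^{-10}$.

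Let $e$ mark the real parts of the coefficients with $\gamma\in\mathcal N$, and let $G$ correspond to $\theta^*$. Then $Z(\theta^*+\zeta e)=0$ exactly when $1+\zeta\sigma GJ\sum_{\mathcal N}\chi_\gamma$ is not invertible. So the spectral radius in Lemma \ref{weight} is at most $CL^{10}/\sigma\le e^{b_0}$. Lemmas \ref{weight} and \ref{low} give
\begin{equation}\label{good}
\log|Z(\theta^*)|\ge U-L^{2-1/30}.
\end{equation}

{\it Almost all perturbations.} Let $\Pi$ be the probability of the set
\[
\mathcal E_0=\{\theta\in\mathcal K:\ \log|Z(\theta)|\le U-\tfrac12L^{2-1/40}\}.
\]
As in \cite{BG}, we use polar coordinates centered at $\theta^*$. They show that, on some segment $[\theta^*,\theta^1]$ with $\theta^1\in\partial\mathcal K$, the set $\mathcal E_0$ has relative length at least $\Pi/d$. By (\ref{U}) and (F1) with $R=\sigma^{-1/2}/3$,
\[
\log|Z(\theta^*+\zeta(\theta^1-\theta^*))|\le U+1,\qquad|\zeta|\le4 .
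\]
Now (\ref{good}) and (F2) yield $L^{2-1/40}\lesssim L^{2-1/30}\log(Cd/\Pi)$. Since $\log d\lesssim\log^3L$, we get $\Pi\le\exp(-L^{1/200})$. Outside $\mathcal E_0$, the inequality of Theorem \ref{det}b holds.
\qed

\section{Proof of the third statement of Theorem \ref{main}}

Write $\Sigma(z)=\Sigma(A,S_{z,t})$. The second argument of $F$ in (\ref{var}) is
\[
v=\dbar g+\frac i2\dbar S_0+\frac{\ov z-\ov w}{8t}.
\]
By Section 5, $\Sigma(z)$ is almost surely subharmonic for the amplitude $A+\delta\xi$. Letting $\delta\to0$, we see that $\rho\ge0$ for every $A$.

For $e\in\C$, let $g_e$ be the bounded harmonic extension of the function $-\Rea(ew)/(4t)$ from $\mathbb D$ to its exterior. The substitution $(z,g)\mapsto(z\pm e,g\pm g_e)$ does not change $v$ in $\mathbb D$. Moreover, $\frac1{2\pi}\|\nabla g_e\|_2^2=|e|^2/(16t^2)$. Hence
\[
\Sigma(z+e)+\Sigma(z-e)\le2\Sigma(z)+\frac{2|e|^2}{16t^2}.
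\]
So $\Sigma(z)-|z|^2/(16t^2)$ is concave, and $\rho\le1/(16t^2)$.

Finally, we bound $\Sigma$ from above by taking $g=0$, and from below by minimizing the integrand pointwise in $\dbar g$. By (\ref{Fb}), both bounds differ from $\int F(A,(\ov z-\ov w)/(8t))\,dw$ by at most $C\int_{\mathbb D}\min(1,t/|z-w|)\,dw$. Also, $F(p,v)=\frac2\pi|p|^2\log(2|v|)+O(\log(1+|v|^{-2}))$ for bounded $p$. Therefore
\[
\Sigma(z)=\frac2\pi\int|A(w)|^2\log\frac{|z-w|}{4t}\,dw+o(1).
\]
This holds as $z\to\infty$ with $t$ fixed, and also as $t\to0$, uniformly in $z$. Since $\partial\dbar\,\frac2\pi\log|z|$ is the delta function, the first limit gives the total mass and the second one gives the initial condition.
\qed

\begin{thebibliography}{99}

\bibitem{AKMM} O. Assainova, C. Klein, K. McLaughlin, P. Miller, A study of the direct spectral transform for the defocusing Davey--Stewartson II equation in the semiclassical limit, arXiv:1710.03429.

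\bibitem{BC} R. Beals, R. Coifman, Linear spectral problems, non-linear equations and the $\dbar$-method, Inverse Problems 5 (1989).

\bibitem{BG} Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973).

\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).

\bibitem{Do} J. Doyle, Analysis of feedback systems with structured uncertainties, IEE Proc. D 129 (1982).

\bibitem{FLPP} D. Ferus, K. Leschke, F. Pedit, U. Pinkall, Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic 2-tori, Invent. Math. 146 (2001).

\bibitem{Ge} P. G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, S\'eminaire EDP, \'Ecole Polytechnique, 1992--1993.

\bibitem{GS} J.-M. Ghidaglia, J.-C. Saut, On the initial value problem for the Davey--Stewartson systems, Nonlinearity 3 (1990).

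\bibitem{HS} M. Hager, J. Sj\"ostrand, Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators, Math. Ann. 342 (2008).

\bibitem{Ho} L. H\"ormander, The analysis of linear partial differential operators I, Springer, 1983.

\bibitem{HSY} B. Hunt, T. Sauer, J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{JM} R. Jenkins, K. McLaughlin, The semiclassical limit of focusing NLS for a family of non-analytic initial data, arXiv:1106.1699.

\bibitem{KMM} S. Kamvissis, K. McLaughlin, P. Miller, Semiclassical soliton ensembles for the focusing nonlinear Schr\"odinger equation, Ann. of Math. Studies 154, Princeton, 2003.

\bibitem{KR} C. Klein, K. Roidot, Numerical study of the semiclassical limit of the Davey--Stewartson II equations, Nonlinearity 27 (2014).

\bibitem{LV} E. Lakshtanov, B. Vainberg, Global solution of the initial value problem for the focusing Davey--Stewartson II system, arXiv:1803.00955.

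\bibitem{LL} P. Lax, C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I, Comm. Pure Appl. Math. 36 (1983).

\bibitem{Le} B. Ya. Levin, Distribution of zeros of entire functions, Amer. Math. Soc., 1980.

\bibitem{Oz} T. Ozawa, Exact blow-up solutions to the Cauchy problem for the Davey--Stewartson systems, Proc. Roy. Soc. London A 436 (1992).

\bibitem{Pe} P. Perry, Soliton solutions and their (in)stability for the focusing Davey--Stewartson II equation, arXiv:1611.00215.

\bibitem{Sj} J. Sj\"ostrand, Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations, arXiv:0802.3584.

\bibitem{Sung} L.-Y. Sung, An inverse scattering transform for the Davey--Stewartson II equations I, II, III, J. Math. Anal. Appl. 183 (1994).

\bibitem{TVZ} A. Tovbis, S. Venakides, X. Zhou, On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. 57 (2004).

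\end{thebibliography}

\end{document}
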